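\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\allowdisplaybreaks

\begin{document}

\title{An Algebra Model for the Operator Limits at Higher Order Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the operator limit of the tridiagonal model of a $\beta$-ensemble at an edge where the equilibrium density vanishes to order $2k+1/2$. For all $\beta>0$ and $k\ge1$, and all one-cut polynomial potentials with no other singular point, the limit is a Schr\"odinger operator whose potential is sampled from a Gibbs measure for a higher KdV Hamiltonian. We prove that this measure is unique. This solves a problem of Krishnapur, Rider and Vir\'ag, with an operator different from the one they proposed. The proof is based on an adaptation of Yan's algebra model for higher order sum rules.
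\end{abstract}

\section{Introduction}

The operator approach to random matrices describes the edge of the spectrum of a large matrix by a random differential operator, and it works at every inverse temperature $\beta>0$. Let $V$ be a real polynomial of even degree with positive leading coefficient. Let $\lambda_1,\dots,\lambda_N$ have density proportional to
\begin{equation}\label{ensemble}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i}e^{-\beta NV(\lambda_i)/2}.
\end{equation}
Give these points Dirichlet$(\beta/2,\dots,\beta/2)$ weights, independent of their positions, and let $J_N$ be the Jacobi matrix of the resulting measure. For uniformly convex $V$, Krishnapur, Rider and Vir\'ag \cite{KRV} proved that $J_N$, centered at the edge and rescaled, converges to the stochastic Airy operator
\begin{equation}\label{SAO}
-\frac{d^2}{dx^2}+x+\frac{2}{\sqrt\beta}B'(x),
\end{equation}
where $B$ is a Brownian motion. Convexity forces the equilibrium density to vanish like a square root. For other $V$ it may vanish to order $2k+1/2$ with $k\ge1$, and we then speak of a higher order edge. In \cite[Section 13]{KRV} the authors raised the problem of finding the operator limit at such an edge, and on heuristic grounds they proposed
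\begin{equation}\label{conj}
\mathcal S_{\beta,k}=-\frac{d^2}{dx^2}+x^{\frac1{2k+1}}+\frac2{\sqrt\beta}\,x^{-\frac k{2k+1}}B'(x).
\end{equation}

Square root edges are well understood. Ram\'irez, Rider and Vir\'ag \cite{RRV} obtained (\ref{SAO}) from the Gaussian model of Dumitriu and Edelman \cite{DE}, and the eigenvalues are universal without convexity \cite{BFG,BEY}. See also \cite{Kwak} for recent work on operator limits. For higher order edges at $\beta=2$, the physics literature \cite{BB,BMP} predicted kernels built from the Painlev\'e I hierarchy. Claeys and Vanlessen \cite{CV} proved this for $k=1$, and Claeys, Its and Krasovsky \cite{CIK} studied the resulting higher order Tracy--Widom laws for all $k$. For general $\beta$, Bekerman, Lebl\'e and Serfaty \cite{BLS} proved a central limit theorem for certain linear statistics. To our knowledge, the operator limit has not been identified for any $k\ge1$, even at $\beta=2$. The difficulty is that the entries of $J_N$ interact through a complicated non-convex polynomial with a degenerate Hessian, so that nonlinear terms survive in the limit.

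Here we identify the limit for all $\beta$ and $k$. The energy of $J_N$ is essentially the coefficient side of a sum rule, as in the work of Gamboa, Nagel and Rouault \cite{GNR} and Breuer, Simon and Zeitouni \cite{BSZ}. To study such expressions on the unit circle, Yan \cite{Yan} encoded them as polynomials modulo the shift and estimated them by their order of vanishing at the critical point. We adapt this idea to Jacobi matrices, and we compute the terms of lowest order instead of only bounding them. They form a KdV Hamiltonian, which governs the law of the limiting potential.

\subsection{Review of Krishnapur, Rider and Vir\'ag \cite{KRV}}

Put $m=2k\ge2$. We assume that the equilibrium measure is $d\mu_V=\frac1{2\pi}h(x)\sqrt{4-x^2}\,dx$ on $[-2,2]$. Here $h$ is the polynomial with
\begin{equation}\label{Vprime}
V'(z)=h(z)\sqrt{z^2-4}+2/z+O(z^{-2}),\qquad z\to\infty.
\end{equation}
For $|E|>2$, let $\Phi(E)$ be the integral of $h(x)|x^2-4|^{1/2}$ over the interval between $E$ and $[-2,2]$. We assume that $2$ is the only singular point, that is,
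\begin{equation}\label{assume}
h>0\text{ on }[-2,2),\qquad \Phi>0,\qquad h(z)=h_m(z-2)^m+O((z-2)^{m+1}),\quad h_m>0.
\end{equation}
The quartic potential of \cite{CV}, for which $h(x)=(x-2)^2/5$, is an example. Constants $C,c>0$ never depend on $N$.

\begin{theorem}[{\cite[Section 2]{KRV}}]\label{thm-model}
The diagonal entries $b_n$ and the off-diagonal entries $a_n>0$ of $J_N$ have density proportional to $e^{-\beta NH_N/2}$, where
\[
H_N=\Tr V(J_N)-2\sum_{n=1}^{N-1}(1-\tau_n)\log a_n,\qquad \tau_n=\frac{n+1/\beta}N.
\]
\end{theorem}

We use two more known facts. First, the empirical measure tends to $\mu_V$ in probability, and $\PP(\|J_N\|\le3)\to1$ because $\Phi>0$; see \cite[Section 2.6]{AGZ} and \cite[Proposition 2.1]{BG}. Second, by \cite[Theorem 1.10]{KMVV}, the entries of the Jacobi matrix $J_V$ of $\mu_V$ have complete asymptotic expansions in powers of $1/n$, which begin with
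\begin{equation}\label{JV}
a_n^V\sim1-\frac{m(m+1)}{4n^2}+\cdots,\qquad b_n^V\sim-\frac{m(m+1)}{2n^2}+\cdots.
\end{equation}

Let $J_0$ be the Jacobi matrix on $\mathbb Z$ with $a_n=1$ and $b_n=0$. If $J$ differs from $J_0$ in finitely many entries, put
\[
\cE(J)=\Tr(V(J)-V(J_0))-2\sum_n\log a_n.
\]
Write $\mathsf T$ and $\mathsf R$ for its transmission and reflection coefficients, and $E_j$ for its eigenvalues. The following is a form of the classical sum rules (compare \cite{DK}).

\begin{lemma}\label{lem-sum}
We have $\cE(J)=\int\log|\mathsf T|^{-2}\,d\mu_V+\sum_j\Phi(E_j)$, where $|\mathsf T|^2=1-|\mathsf R|^2$.
\end{lemma}

\subsection{An algebra model for edges}

Let $\mathcal A$ be the ring of real polynomials in variables $u_n$, $n\in\mathbb Z$. Let $S$ be the shift and $\Delta=S-1$. Following \cite{Yan}, encode $u_{n_1}\cdots u_{n_p}$ by the symmetrization of $x_1^{n_1}\cdots x_p^{n_p}$. Summing over all translates then corresponds to working modulo $x_1\cdots x_p-1$. Our version of Yan's degree function is the \emph{weight}, defined as $2p$ plus the order of vanishing at $(1,\dots,1)$. We write $O_W$ for terms of weight at least $W$. A polynomial is $O_W$ exactly when it is a linear combination of products of factors $\Delta^iu_n$ with $\sum(i+2)\ge W$.

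Setting $u_n=e^{n\partial}u$ embeds $\mathcal A$ densely in the ring $\widehat{\mathcal A}$ of formal series in $u,u',u'',\dots$, where $u^{(i)}$ has weight $i+2$. This ring contains the Gelfand--Dikii polynomials $R_i$ \cite{GD}, of weight $2i$. They are defined by $R_0=1$ and
\begin{equation}\label{GD}
4(\zeta+u)g^2-2gg''+(g')^2=4\zeta,\qquad g=\sum_{i\ge0}R_i\zeta^{-i}.
\end{equation}
Differentiating gives
\begin{equation}\label{Lenard}
R_{i+1}'=\tfrac14R_i'''-uR_i'-\tfrac12u'R_i.
\end{equation}
The flows $u_t=R_i'$ commute, and $2(-1)^{i+1}R_{i+1}$ is the variational derivative of a density $\cP_i$ of weight $2i+4$, the $i$th KdV Hamiltonian. For example $\cP_0=u^2/2$. Integrating by parts, we can take
\[
\cP_m=2^{-2m-1}(u^{(m)})^2+\cW(u,u',\dots,u^{(m-1)}),
\]
where all terms of $\cW$ have degree at least three. The algebra model gives the following normal form of the energy. Put $\gamma=m+5/4$.

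\begin{theorem}\label{thm-alg}
There is $F=-u_0/2+O_3$ in $\mathcal A$ with the following property. Write
\begin{equation}\label{coords}
a_n=1-u_n/4,\qquad b_n=S^nF+w_n,\qquad v=(u,w),\qquad Dv=(\Delta^mu,w).
\end{equation}
Then, for finitely supported $v$,
\begin{equation}\label{normal}
\cE=\langle Dv,QDv\rangle+\frac{h_m}2\sum_n\cW(u_n,\Delta u_n,\dots,\Delta^{m-1}u_n)+\sum_ne_n.
\end{equation}
Here $Q$ is a symmetric convolution operator of finite range. Its $2\times2$ symbol $Q(\xi)$ is positive definite for every $\xi$, and $Q(0)$ is diagonal with $Q_{11}(0)=2^{-2m-2}h_m$. The $e_n$ are the translates of one function of finitely many variables. If
\begin{equation}\label{size}
|\Delta^iu|\le K\rho^{-i-2}\quad(0\le i<m),\qquad |\Delta^mu|,\,|w|\le K\rho^{-\gamma}
\end{equation}
within a fixed distance of $n$, and $\rho$ is large in terms of $K$, then $|e_n|\le C_K\rho^{-2m-4-1/4}$.
\end{theorem}

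\begin{remark}
All terms are local. So (\ref{normal}) also computes the change of $\cE$ when finitely many entries of an arbitrary Jacobi matrix are changed.
\end{remark}

\subsection{Higher order operator limits}

The limiting potential has the formal density
\begin{equation}\label{formal}
\exp\Big(-\frac\beta4\int_0^\infty\big(\cP_m(u)-xu\big)\,dx\Big).
\end{equation}
To make this precise, for $f\in C^{m-1}$, $\phi\in C_c^\infty$ and continuous $s$ define
\[
\cD_s(f,\phi)=\int\Big(2^{-2m-1}\big((\phi^{(m)})^2-2f^{(m-1)}\phi^{(m+1)}\big)+\cW(f+\phi)-\cW(f)-s\phi\Big)dx.
\]
This is the change of $\int(\cP_m(f)-sf)$ when $\phi$ is added to $f$. We write $\cD$ when $s(x)=x$. A probability measure on $C^{m-1}(0,\infty)$ is a \emph{Gibbs measure} if
\begin{equation}\label{gibbs}
\EE\big[\Psi(u+\phi)e^{-\beta\cD(u,\phi)/4}\big]=\EE\,\Psi(u)
\end{equation}
for all $\phi\in C_c^\infty(0,\infty)$ and all Borel $\Psi\ge0$ (compare \cite{AKR}).

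We also need boundary conditions. On constants, $-2R_{m+1}(u)=c_mu^{m+1}$ with $c_m=2^{-2m-1}\binom{2m+2}{m+1}$. Put $u_*(x)=m(m+1)/x^2$, and define a profile $\bar u$ and a length $\omega$ by
\[
\bar u=u_*,\quad\omega=x\qquad(x\le1),\qquad\qquad
\bar u=(x/c_m)^{\frac1{m+1}},\quad\omega=\bar u^{-1/2}\qquad(x>1).
\]
The distance of $u$ from the profile is
\begin{equation}\label{dist}
d(x)=\sum_{i<m}\omega(x)^{i+2}\,|u^{(i)}(x)-\bar u^{(i)}(x)|.
\end{equation}
We call a Gibbs measure \emph{admissible} if almost surely $d(x)\to0$ both as $x\to0$ and as $x\to\infty$. The \emph{jet} of $u$ is $(u,\dots,u^{(m-1)})$.

\begin{theorem}\label{thm-gibbs}
For every $\beta>0$ and $k\ge1$ there is exactly one admissible Gibbs measure $\PP_{\beta,k}$. Given the jets at two points $a<b$, the law of $u$ on $[a,b]$ is that of an $(m-1)$ times integrated Brownian motion of variance $2^{2m+2}/\beta$, conditioned on these jets and reweighted by $\exp(-\frac\beta4\int_a^b(\cW(u)-xu))$.
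\end{theorem}

For $u$ with law $\PP_{\beta,k}$, let $\mathcal H_{\beta,k}$ be the Friedrichs extension of $-d^2/dx^2+u$ from $C_c^\infty(0,\infty)$. Put
\[
L=(h_mN)^{1/(2m+3)}.
\]
Embed $\mathbb R^N$ in $L_2(0,\infty)$ by sending the $n$th coordinate vector to $\sqrt L\,1_{((n-1)/L,\,n/L]}$. With $u_n=4(1-a_n)$, let $u^N$ be the piecewise linear function whose value at $n/L$ is $(L^{i+2}\Delta^iu_n)_{i<m}$. Our main result is the following.

\begin{theorem}\label{thm-main}
Assume (\ref{assume}), and let $\beta>0$. Then $u^N$ converges in law, locally uniformly on $(0,\infty)$, to the jet of $u\sim\PP_{\beta,k}$. Jointly with this,
\[
L^2(2-J_N)\longrightarrow\mathcal H_{\beta,k}
\]
in the following sense. For every $p$, the $p$th smallest eigenvalue converges, and the corresponding unit eigenvector converges in $L_2(0,\infty)$ up to sign.
\end{theorem}

\begin{remark}
This is the mode of convergence used in \cite{KRV}. For $k=1$ the density (\ref{formal}) is
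\[
\exp\Big(-\frac\beta{128}\int_0^\infty\big((u'')^2+10u(u')^2+5u^4-32xu\big)dx\Big),
\]
with $u\sim6/x^2$ at zero and $u\sim(8x/5)^{1/3}$ at infinity. For $k=0$ the same recipe formally gives (\ref{SAO}).
\end{remark}

\begin{remark}
The potential of $\mathcal H_{\beta,k}$ is $C^{2k-1}$ and has an inverse square singularity, so no rescaling turns it into (\ref{conj}). Up to constants, (\ref{conj}) is what one gets from (\ref{formal}) by dropping all derivatives and making a Gaussian approximation. At $x$ of order one the dropped terms are as large as the others.
\end{remark}

\begin{remark}
We do not treat several cuts, further singular points, or potentials that depend on $N$.
\end{remark}

The proof has five parts. Section \ref{sec-sum} uses sum rules to classify the ground states, and Section \ref{sec-alg} proves Theorem \ref{thm-alg}. Section \ref{sec-coef} combines the two to bound the entries of $J_N$ at all scales. Theorem \ref{thm-gibbs} is proved in Section \ref{sec-gibbs}, and Theorem \ref{thm-main} in Section \ref{sec-op}.

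\section{Proofs of the sum rules part}\label{sec-sum}

We first verify Lemma \ref{lem-sum} and record its continuous analogue. We then study configurations whose energy cannot be lowered locally.

\begin{proof}[Proof of Lemma \ref{lem-sum}]
The determinant $\det((z-J)(z-J_0)^{-1})$ equals $\mathsf T(z)^{-1}\prod_na_n$ and tends to $1$ at infinity. Write the trace as the integral of $V$ against its logarithmic derivative over a large circle. Integrating by parts and using (\ref{Vprime}), we get
\[
\cE(J)=\frac1{2\pi i}\oint h(z)\sqrt{z^2-4}\,\log\mathsf T(z)\,dz.
\]
Collapse the contour onto the real axis. The interval $(-2,2)$ gives the first term. Outside it, the argument of $\mathsf T$ counts eigenvalues, which gives the second.
\end{proof}

For $-d^2/dx^2+q$ with $q\in C_c^\infty(\mathbb R)$, the trace formulas of Zakharov and Faddeev \cite{ZF} say that
\begin{equation}\label{ZF}
\int\cP_i(q)=\frac2\pi\int_0^\infty\chi(\lambda)\lambda^{1/2}\log|\mathsf T(\lambda)|^{-2}d\lambda+4\sum_j\int_0^{|E_j|}\chi(-t)t^{1/2}dt
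\end{equation}
with $\chi(\lambda)=\lambda^i$. Let $U\ge0$ be a constant and $s=c_mU^{m+1}$. By (\ref{GD}), $g(\zeta;U+q)=\sqrt{\zeta/(\zeta+U)}\,g(\zeta+U;q)$. Multiplying by $\zeta^m$ and taking the residue at infinity gives
\[
R_{m+1}(U+q)=\sum_{i=0}^{m+1}\binom{m+1/2}{m+1-i}(-U)^{m+1-i}R_i(q).
\]
Hence $\cD_s(U,q)=\sum_{i=0}^m\binom{m+1/2}{m-i}U^{m-i}\int\cP_i(q)$. So $\cD_s(U,q)$ equals the right side of (\ref{ZF}) with
\begin{equation}\label{chi}
\chi(\lambda)=\sum_{i=0}^m\binom{m+1/2}{m-i}U^{m-i}\lambda^i=C_m\int_0^1\frac{(U+\lambda t)^m}{\sqrt{1-t}}\,dt,\qquad C_m>0.
\end{equation}
Since $m$ is even, $\chi(\lambda)>0$ unless $U=\lambda=0$.

By (\ref{Lenard}), $R_i(u_*)=\alpha_ix^{-2i}$, where $(2i+2)\alpha_{i+1}=(2i+1)(i(i+1)-m(m+1))\alpha_i$. Thus
\begin{equation}\label{ustar}
R_{m+1}(u_*)=0,\qquad R_i(u_*)\ne0\quad(i\le m).
\end{equation}

\begin{lemma}\label{lem-ground}
(i) Let $J$ be a bounded Jacobi matrix on $\mathbb Z$ with $\inf a_n>0$. If no change of finitely many entries lowers $\cE$, then $J=J_0$.

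(ii) Let $U\ge0$ and $s=c_mU^{m+1}$. If $f\in C^{m-1}(\mathbb R)$ has a bounded jet and $\cD_s(f,\phi)\ge0$ for all $\phi$, then $f=U$.

(iii) There is $\delta_0>0$ with the following property. Let $f\in C^{m-1}(0,\infty)$, let $x^{i+2}f^{(i)}$ be bounded for $i<m$, and let $\cD_0(f,\phi)\ge0$ for all $\phi\in C_c^\infty(0,\infty)$. If $\sum_{i<m}x^{i+2}|f^{(i)}-u_*^{(i)}|\le\delta_0$ for all small $x$, then $f=u_*$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-ground}]
In (ii) and (iii), $f$ is a weak solution of $-2R_{m+1}(f)=s$, with $s=0$ in (iii). This equation expresses $f^{(2m)}$ through derivatives of order less than $m$ of polynomials in the jet. By bootstrapping, $f$ is smooth, and its derivatives on an interval are bounded in terms of the jet on a larger interval.

We treat (i) and (ii) together. For a long interval $I$, let $q_I$ be $J-J_0$ with the entries outside $I$ deleted, or $f-U$ cut off smoothly within unit distance of $\partial I$. Let $\cE_I$ be $\cE(J_0+q_I)$ or $\cD_s(U,q_I)$, respectively. Subtracting $q_I$ from $J$ or $f$ changes the energy by $-\cE_I$ plus boundary terms, and this change is nonnegative. Hence
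\begin{equation}\label{bdry}
\cE_I\le C\theta_I,
\end{equation}
where $\theta_I$ is the size of $J-J_0$, or the $C^m$ norm of $f-U$, within a bounded distance of $\partial I$. In particular $\cE_I$ is bounded.

The sum rules for $V=x^2/2$ and for $\cP_0$ control $\|q_I\|_2^2$. Consider their spectral sides. Outside an $\epsilon$-neighborhood of the edge ($2$ or $0$) they contribute at most $C_\epsilon\cE_I$, by (\ref{assume}) and (\ref{chi}). Inside it they contribute at most $C\epsilon|I|$. Indeed, there are $O(|I|)$ eigenvalues, and transfer matrices give $\log|\mathsf T|^{-2}\le C|I|+|\log t|$ at distance $t$ from the edge. Thus $\|q_I\|_2^2=o(|I|)$. Using interpolation in case (ii), we find intervals $I$ that exhaust the line with $\theta_I\to0$.

Along them $\cE_I\to0$. So $\mathsf R\to0$ locally in measure, and all eigenvalues tend to the free spectrum. On the free spectrum, the diagonal Green function of the truncated operator is the free one times $|\psi_+|^2+\mathsf R\psi_+^2$, where $\psi_+$ is a Jost solution. Its argument therefore differs from the free argument by at most $\arcsin|\mathsf R|$. So the arguments converge boundedly, and locally in measure on $\mathbb R$, to the free argument. Now use the exponential Herglotz representation, as in \cite{GS}. It shows that at each point the diagonal Green function of $J$, or of $-d^2/dx^2+f-U$, is a constant multiple of the free one. The expansion at infinity shows that the constant is $1$, and its next terms give $J=J_0$ or $f=U$.

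Part (iii) singles out one of the rational KdV potentials of \cite{AM}, and we prove it directly. By scaling, $|f^{(i)}|\le C_ix^{-i-2}$ for all $i$, with absolute constants when $x$ is small. By interpolation and (\ref{ustar}), if $\delta_0$ is small then
\begin{equation}\label{nondeg}
|R_m(f)|\ge cx^{-2m}\quad\text{for small }x.
\end{equation}
By (\ref{Lenard}) and decay at infinity, $R_i(f)=0$ for all $i>m$. So $g(x,\kappa)=\sum_{i\le m}R_i(f)\kappa^{-2i}$ solves (\ref{GD}) with $\zeta=\kappa^2$. For $\kappa\in\mathbb C\setminus\{0\}$ and $x\ge C/|\kappa|$ we have $|g-1|\le\frac12$, and
\[
\psi(x,\kappa)=\sqrt g\,\exp\Big(-\kappa x+\kappa\int_x^\infty(g^{-1}-1)\Big)
\]
solves $\psi''=(f+\kappa^2)\psi$. Extend it to all $x>0$ by this equation. It is analytic in $\kappa\ne0$, and $e^{\kappa x}\psi\to1$ as $\kappa\to\infty$. As $\kappa\to0$ it grows at most like a power of $1/|\kappa|$, by Gronwall's inequality on $[x,C/|\kappa|]$. Hence $e^{\kappa x}\psi$ is a polynomial in $1/\kappa$.

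The product $\psi(x,\kappa)\psi(x,-\kappa)$ equals $g$ for large $x$. It does so for all $x$, since both solve the same third order linear equation. The Wronskian of the two factors is $2\kappa$. Therefore $P(x,\kappa)=\kappa^me^{\kappa x}\psi$ is a monic polynomial of degree $m$ in $\kappa$. By (\ref{nondeg}), its roots have modulus at least $c/x$ when $x$ is small. For such $x$ and $\kappa$ near $0$, the function
\[
\Theta=2\kappa x+\log\frac{P(x,-\kappa)}{P(x,\kappa)}\qquad\text{satisfies}\qquad\partial_x\Theta=\frac{2\kappa}g=O(\kappa^{2m+1}).
\]
So for $1\le p\le2m$ its coefficient of $\kappa^p$ does not depend on $x$. That coefficient is also $O(x^p)$, so it vanishes.

The same holds for the polynomial $P_*$ of $u_*$. Hence $P(\kappa)P_*(-\kappa)-P(-\kappa)P_*(\kappa)$ is $O(\kappa^{2m+1})$, and it is zero because its degree is at most $2m$. So $P$ and $P_*$ have the same coefficient $p(x)$ of $\kappa^{m-1}$. The equation for $\psi$ gives $f=-2p'=u_*$ for small $x$. Uniqueness for the equation $R_{m+1}(f)=0$ extends this to all $x$.
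\end{proof}

\begin{lemma}\label{lem-lin}
Let $\cL$ be the linearization of $-2R_{m+1}$. At the constant $1$ it has a positive symbol. At $u_*$ it is an Euler operator of order $2m$, whose kernel is spanned by $x^{-2j-1}$ and $x^{2m+2j}$, $1\le j\le m$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-lin}]
At $1$ the symbol is $\chi(\xi^2/4)$, with $U=1$ in (\ref{chi}). At $u_*$, homogeneity gives $\cL x^t=p(t)x^{t-2m}$ with $\deg p=2m$. Since the KdV flows commute and $R_{m+1}(u_*)=0$, the function $\cL(R_j(u_*)')$ is constant. It has negative degree, so it is zero. By (\ref{ustar}), $p(-2j-1)=0$ for $1\le j\le m$. Finally $\cL$ is formally symmetric, so $p(t)=p(2m-1-t)$.
\end{proof}

\section{Proofs of the algebra part}\label{sec-alg}

We compute the gradient of $\cE$ in $\widehat{\mathcal A}$, and then recover $\cE$ from it modulo the shift.

\begin{proof}[Proof of Theorem \ref{thm-alg}]
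\emph{The gradient.} For large $|z|$ put $G=(z-J)^{-1}$ and
\[
g_n=\sqrt{z^2-4}\,G_{nn},\qquad\tilde g_n=\sqrt{z^2-4}\,(1+2a_nG_{n,n+1}).
\]
Let $[z^{-1}]$ denote the coefficient of $z^{-1}$ at infinity. By (\ref{Vprime}),
\[
\frac{\partial\cE}{\partial b_n}=V'(J)_{nn}=[z^{-1}]hg_n,\qquad
a_n\frac{\partial\cE}{\partial a_n}=2a_nV'(J)_{n,n+1}-2=[z^{-1}]h\tilde g_n.
\]
Writing $G$ in terms of Weyl solutions gives
\[
\tilde g_n+\tilde g_{n-1}=2(z-b_n)g_n,\qquad\tilde g_n^2-4a_n^2g_ng_{n+1}=z^2-4.
\]
These are identities between Laurent series whose coefficients are polynomials in the entries. So we may substitute $a_n=S^na$ and $b_n=S^nb$, where $a=1-u/4$ and $b=O_2$ is any element of $\widehat{\mathcal A}$. Write $g=g_0$. The first identity gives $\tilde g_0=e^{\partial/2}\sech(\partial/2)[(z-b)g]$, and the second becomes
\begin{equation}\label{discGD}
\big(\sech(\partial/2)[(z-b)g]\big)^2-4(e^{-\partial/2}a)^2(e^{-\partial/2}g)(e^{\partial/2}g)=z^2-4.
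\end{equation}
This has the form $(z^2-4)(g^2-1)=\mathcal B(g,g)$, where $\mathcal B$ is bilinear, is polynomial in $z$, and raises the weight by at least two. Denote the part of weight $W$ by a superscript $[W]$. Then $g^{[0]}=1$, $g^{[1]}=0$ and
\begin{equation}\label{recursion}
2(z^2-4)g^{[W]}=2zb^{[W]}+\cdots,
\end{equation}
where the omitted terms involve only $z$, $u$ and the lower parts of $g$ and $b$. By induction, $g^{[W]}$ is rational in $z$, with poles only at $\pm2$ and of order at most $W/2$.

We now choose the $b^{[W]}$ successively so that the right side of (\ref{recursion}) vanishes at $z=-2$. Then $g$ has no pole at $-2$. For $W=2$ the right side is $2zb^{[2]}-2u$, so $b=-u/2+O_3$.

Give $\zeta=z-2$ weight two. By the bound on the poles, $g$ then has no terms of negative weight. The weight two part of (\ref{discGD}) is exactly (\ref{GD}) for the weight zero part of $g$, so that part is $\sum R_i\zeta^{-i}$. Since $[z^{-1}]$ is now the residue at $z=2$, and $h=h_m\zeta^m+\cdots$, we obtain
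\begin{equation}\label{gradient}
\frac{\partial\cE}{\partial b_0}=h_mR_{m+1}+O_{2m+3},\qquad\frac{\partial\cE}{\partial a_0}=2h_mR_{m+1}+O_{2m+3}.
\end{equation}
Choose $F\in\mathcal A$ with $F=b+O_{2m+3}$. Then (\ref{gradient}) holds at $w=0$ in the coordinates (\ref{coords}). By the chain rule,
\begin{equation}\label{reduced}
\frac{\partial}{\partial u_0}\cE(u,0)=\Big(-\frac14\cdot2-\frac12\Big)h_mR_{m+1}+O_{2m+3}=-h_mR_{m+1}+O_{2m+3}.
\end{equation}

\emph{The expansion.} Replace $\log a_n$ by its Taylor polynomial of degree $m+2$. Under (\ref{size}) the error is $O(\rho^{-2m-6})$, and (\ref{reduced}) is not affected. Now $\cE$ is a polynomial, which we expand in powers of $w$. Note that (\ref{size}) gives $\Delta^iu=O(\rho^{-\gamma})$ for all $i\ge m$.

Terms with two or more factors $w$ are either quadratic, and go into $Q$, or are $O(\rho^{-2\gamma-2})$, and go into $e_n$.

The terms with one factor $w$ are $\sum_nw_nS^n(\partial\cE/\partial b_0)$, and $\partial\cE/\partial b_0=O_{2m+2}$. The linear part of this derivative is divisible by $\Delta^{m+1}$. It goes into $Q$ and contributes nothing to $Q(0)$. Its nonlinear part is $O(\rho^{-m-3})$: each product either has all orders below $m$, and is $O(\rho^{-2m-2})$, or is $O(\rho^{-\gamma-2})$. So these terms are $O(\rho^{-\gamma-m-3})$, and go into $e_n$.

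It remains to treat $\cE(u,0)$. By (\ref{reduced}), the gradient of
\[
\cE(u,0)-\frac{h_m}2\sum_n\cP_m(u_n,\dots,\Delta^mu_n)
\]
is $O_{2m+3}$. Applying Euler's identity to each homogeneous component, we see that this difference is the sum of the translates of a polynomial that is $O_{2m+5}$. Its quadratic part has a symbol that vanishes to order greater than $2m$. It goes into $Q_{11}$ and does not change $Q_{11}(0)$.

In a product of degree at least three, if the highest order of differencing exceeds the second highest by two or more, we sum by parts once. This preserves the weight and lowers the sum of the squares of the orders. So we may assume that the two highest orders differ by at most one. If all orders are below $m$, the product is $O(\rho^{-2m-5})$. Otherwise it is $O(\rho^{-\gamma-(m+1)-2})$. Since $\gamma+m+3=2m+4+1/4$, we have proved (\ref{normal}) and the bound on $e_n$.

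\emph{Positivity.} Put $y_n=a_n-1$ and $\hat y(\xi)=\sum y_ne^{in\xi}$, and define $\hat b$ in the same way. To first order in $(y,b)$,
\[
|\mathsf R(2\cos\theta)|=\frac{|\hat b(2\theta)+2e^{i\theta}\hat y(2\theta)|}{2\sin\theta}.
\]
By Lemma \ref{lem-sum} and Fatou's lemma, the symbol of the quadratic part of $\cE$ is at least
\[
\frac14\sum_\pm h\big(\pm2\cos(\xi/2)\big)\,\big|\hat b\pm2e^{i\xi/2}\hat y\big|^2.
\]
This is positive definite for $0<|\xi|\le\pi$, and so is $Q(\xi)$. At $\xi=0$ it gives $Q_{22}(0)\ge h(-2)/4>0$.
\end{proof}

\section{Proofs of the Jacobi coefficients part}\label{sec-coef}

We show that with high probability $J_N$ almost minimizes the energy at all scales below $L$. Bounds on its entries then follow from Lemma \ref{lem-ground} by blow-up arguments, modeled on those of \cite{PQS,LS} for elliptic equations.

Put $u_n=0$ for $n\notin[1,N-1]$. Define $w_n$ by (\ref{coords}) for $1\le n\le N$, and put $w_n=0$ otherwise. This change of variables has constant Jacobian. Set $H_N=\infty$ if some $a_n\le0$. Then for every deterministic $\eta$ supported in $[1,N-1]$ and every $\Psi\ge0$,
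\begin{equation}\label{shift}
\EE\big[\Psi(v+\eta)e^{-\beta N(H_N(v+\eta)-H_N(v))/2}\big]\le\EE\,\Psi(v).
\end{equation}

Fix a dense sequence $(\phi_i)$ in $C_c^\infty(\mathbb R)$. We require that it contain $0$, and that every finitely supported rational sequence be the restriction of some $\phi_i$ to $\mathbb Z$. For powers of two $1\le\ell\le\rho$ and $j\in\ell\mathbb Z$, consider the shifts
\begin{equation}\label{eta}
\eta_n=\rho^{-\gamma}\ell^{-3/4}\Big(\ell^m\phi_i\Big(\frac{n-j}\ell\Big),\ \phi_{i'}\Big(\frac{n-j}\ell\Big)\Big).
\end{equation}
Their natural energy is $\varepsilon=\rho^{-2\gamma}\ell^{-1/2}$. Put $\Lambda=h_mN\varepsilon=(L/\rho)^{2m+3}(\rho/\ell)^{1/2}$. For $A\ge2$, let $\cG_{N,A}$ be the event that the following hold.

\begin{itemize}
\item[(G1)] $\|J_N\|\le3$, the eigenvalues are $N^{-6}$-separated, and all weights are at least $N^{-1-4/\beta}$.
\item[(G2)] $|a_n-a_n^V|+|b_n-b_n^V|\le\epsilon_N$ for $n\le1/\epsilon_N$.
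\item[(G3)] $H_N(v+\eta)-H_N(v)\ge-\varepsilon\Lambda^{-1/2}$ for all shifts (\ref{eta}) supported in $[1,N-1]$ with $\rho\le L/A$, $0\le j\le\Lambda^3\ell$ and $i,i'\le\Lambda$.
\end{itemize}

\begin{lemma}\label{lem-good}
If $\epsilon_N\to0$ slowly enough, then $\lim_{A\to\infty}\liminf_{N\to\infty}\PP(\cG_{N,A})=1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-good}]
Given the other points, $\lambda_1$ has density proportional to $|P|^\beta e^{-\beta NV/2}$, where $P$ is a polynomial of degree less than $N$. On an interval of length $1/N$ that meets $[-3,3]$, the exponential varies by a bounded factor. By Markov's inequality for polynomials, $|P|$ exceeds half its maximum over that interval on a subinterval of length $cN^{-3}$. So the density is at most $CN^3$ on $[-3,3]$, and a union bound gives the separation. Each weight is below $t$ with probability at most $C(Nt)^{\beta/2}$. This proves (G1).

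The Dirichlet averages of bounded quantities have variance $O(1/N)$. So the moments of the spectral measure tend to those of $\mu_V$ in probability. Each entry is a continuous function of finitely many moments, which gives (G2).

By (\ref{shift}), one shift violates (G3) with probability at most $e^{-c\sqrt\Lambda}$. The sum of $C\Lambda^5e^{-c\sqrt\Lambda}$ over $\ell\le\rho\le L/A$ tends to $0$ as $A\to\infty$, uniformly in $N$.
\end{proof}

The natural scale at the site $j$ is
\[
r(j)=\min\big(j,\ L(L/j)^{1/(2m+2)}\big).
\]
This function is $1$-Lipschitz and at most $L$, and $\tau_j\le Cr(j)^{-2m-2}$. If $r(j)\to\infty$, then $j\to\infty$ and $j/N\to0$.

We use (G3) only along sequences with $\rho/L\to0$, and with either $j=0$ or $r(j)\ge c\rho$. Then $\Lambda\to\infty$ and $j\le C\ell\Lambda^2$. So for all fixed $i,i'$, provided $\eta$ is supported in $[1,N-1]$,
\begin{equation}\label{almost}
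\liminf\varepsilon^{-1}\big(H_N(v+\eta)-H_N(v)\big)\ge0.
\end{equation}

Let $\nu(j)$ be the least $\nu\ge0$ such that
\begin{equation}\label{nu}
\begin{gathered}
|\Delta^iu_j|\le\nu^{i+2}\quad(i<m),\qquad|w_j|\le\nu^\gamma,\\
|\Delta^{m-1}u_{j+l}-\Delta^{m-1}u_j|\le\nu^\gamma l^{1/4}\quad(1\le l\le r(j)/2).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-limit}
Consider a sequence of configurations, scales $\rho\to\infty$ and centers $j$, and an open interval $I$. Suppose that at the sites $j+\lfloor\rho x\rfloor$, locally uniformly in $x\in I$, we have $\nu\le C/\rho$, $r\ge c\rho$ and $\rho^{2m+2}\tau/h_m\to s(x)$. Then along a subsequence $\rho^{i+2}\Delta^iu_{j+\lfloor\rho x\rfloor}\to f^{(i)}(x)$ locally uniformly for $i<m$, where $f\in C^{m-1}(I)$. Moreover, for $\phi\in C_c^\infty(I)$ and $\eta_n=(\rho^{-2}\phi((n-j)/\rho),0)$,
\[
\rho^{2m+3}\big(H_N(v+\eta)-H_N(v)\big)\to\frac{h_m}2\cD_s(f,\phi).
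\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-limit}]
The first claim is the Arzel\`a--Ascoli theorem. For the second, both $v$ and $v+\eta$ satisfy (\ref{size}) near the support of $\eta$, which has $O(\rho)$ sites. The change of $H_N$ is the change of $\cE+2\sum\tau_n\log a_n$, and we use (\ref{normal}). The $e_n$ contribute $O(\rho^{-2m-3-1/4})$. Since $Q_{21}(0)=0$, the pairing of $w$ with $\eta$ is $O(\rho\cdot\rho^{-\gamma}\rho^{-m-3})$, which is of the same order. In $\langle\Delta^mu,Q_{11}\Delta^m\eta^1\rangle$, where $\eta^1$ is the first component, we sum by parts once. What remains are Riemann sums for $\frac{h_m}2\cD_s(f,\phi)$, with $-s\phi$ coming from the logarithm.
\end{proof}

Let $d_N$ be defined as in (\ref{dist}), with $u^N$ in place of the jet of $u$.

\begin{lemma}\label{lem-apriori}
Fix $A$. There is $C$, and for each $\delta>0$ there is $K$, such that for large $N$ the following hold on $\cG_{N,A}$.

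(a) $\nu(j)\le C/r(j)$ for $1\le j\le N$.

(b) $d_N(j/L)\le\delta$ if $K\le j\le L/K$ or $KL\le j\le L^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-apriori}]
(a) Suppose that along a sequence of configurations the maximum of $r\nu$, attained at $j$, tends to infinity. By (G1), $\nu$ is bounded, so $r(j)\to\infty$. Since $r$ is $1$-Lipschitz, $\nu\le2\nu(j)$ within distance $r(j)/2$ of $j$. Choose a power of two $\rho$ comparable to $1/\nu(j)$, with $\rho=1$ if $\nu(j)$ stays bounded below. Then $r(j)/\rho\to\infty$. Hence $\rho/L\to0$, and $\rho^{2m+2}\tau\to0$ near $j$.

One of the inequalities (\ref{nu}) at $j$ is an equality. If it is the last one, the bound on $\Delta^{m-1}u$ forces its lag to satisfy $l=O(\rho)$. After passing to a subsequence we are in one of four cases. In each we center the shifts at the multiple of $\ell$ nearest to $j$.

\emph{Case 1: $\rho=1$.} The translates of $v$ converge pointwise, and the equality shows that the limit is not zero. Take $\ell=1$ in (\ref{almost}). The shift that raises one $a_n$ by $1$ changes $H_N$ by at most $C+2(1-\tau_n)\log a_n$, so $\inf a_n>0$ in the limit. By (\ref{almost}) and continuity, no finite change lowers $\cE$ at the limit. This contradicts Lemma \ref{lem-ground}(i).

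\emph{Case 2: $\rho\to\infty$, and the equality is for some $\Delta^iu_j$ or for a lag comparable to $\rho$.} Take $\ell=\rho$. Lemma \ref{lem-limit} and (\ref{almost}) give $f\ne0$ on $\mathbb R$ with a bounded jet and $\cD_0(f,\phi)\ge0$ for all $\phi$. This contradicts Lemma \ref{lem-ground}(ii).

In the remaining cases $\rho\to\infty$, and we take $\ell=o(\rho)$. Both $v$ and $v+\eta$ satisfy (\ref{size}). So all terms of $H_N$ other than $\langle Dv,QDv\rangle$ change by $O(\ell\rho^{-2m-4})=O(\varepsilon(\ell/\rho)^{3/2})$, which is negligible.

\emph{Case 3: the equality is for a lag $l\to\infty$ with $l=o(\rho)$.} Take $\ell$ comparable to $l$, and $\phi_{i'}=0$. Along a subsequence,
\[
\rho^\gamma\ell^{-1/4}\big(\Delta^{m-1}u_{j+\lfloor\ell x\rfloor}-\Delta^{m-1}u_j\big)\to Z(x)
\]
locally uniformly, where $Z$ is not constant and $|Z(x)|\le C|x|^{1/4}$. The pairing of $w$ with $\eta$ is $O(\varepsilon\ell^{-1/4})$. So (\ref{almost}) gives $\int((\phi^{(m)})^2-2Z\phi^{(m+1)})\ge0$ for all $\phi$. Thus $Z^{(m+1)}=0$ in the sense of distributions, and $Z$ is a polynomial. This contradicts its growth.

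\emph{Case 4: the equality is for $w_j$ or for a bounded lag.} Take $\ell=1$. The translates of $\rho^\gamma Dv$ converge pointwise to a bounded sequence $Y=(Y^1,Y^2)\ne0$. The sums of $Y^1$ over intervals of length $l$ are $O(l^{1/4})$. By (\ref{almost}), $2\langle Y,QD\phi\rangle+\langle D\phi,QD\phi\rangle\ge0$ for all finitely supported $\phi$, so $D^*QY=0$. Hence the second component of $QY$ vanishes, and the first is a bounded polynomial, that is, a constant. Now $Q^{-1}$ is convolution with a summable sequence, and $Q(0)$ is diagonal. So $Y^2=0$ and $Y^1$ is constant. The bound on its sums gives $Y^1=0$, a contradiction.

(b) We may assume $\delta\le\delta_0$. By (\ref{JV}) there is $K_0$ such that the entries of $J_V$ satisfy $\sum_{i<m}j^{i+2}|\Delta^iu_j-u_*^{(i)}(j)|\le\delta/2$ for $j\ge K_0$. For $j\le L$, this sum formed with the entries of $J_N$ is $d_N(j/L)$. Let $j_N$ be the first $j\ge K_0$ at which it exceeds $\delta$. By (G2), $j_N\to\infty$.

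Suppose that $j_N/L\to0$ along a sequence. Take center $0$ and $\ell=\rho$, with $j_N/\rho\to x_0\in[1,2]$. By (a), Lemma \ref{lem-limit} and (\ref{almost}), we get a function $f$ that satisfies the hypotheses of Lemma \ref{lem-ground}(iii) but whose jet at $x_0$ differs from that of $u_*$. This is impossible, so $j_N\ge cL$. This proves the bound on the first range.

If the bound fails on the second range, it fails along a sequence with $j/L\to\infty$ and $j\le L^2$. Take $\ell=\rho$ comparable to $r(j)$. Then $\rho\to\infty$, $\rho/L\to0$ and $\rho/j\to0$. Along a subsequence, $\rho^{2m+2}\tau/h_m$ tends to a constant $s>0$ near $j$. By (a), Lemma \ref{lem-limit}, (\ref{almost}) and Lemma \ref{lem-ground}(ii), the limit $f$ is the constant $(s/c_m)^{1/(m+1)}$. This says that $d_N(j/L)\to0$, a contradiction.
\end{proof}

\section{Proofs of the Gibbs measure part}\label{sec-gibbs}

We obtain an admissible Gibbs measure as a limit of the matrix model, and then prove that there is only one.

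Note that (\ref{gibbs}) follows if the inequality $\le$ holds for all $\phi$ and $\Psi$. Indeed, apply the inequality for $-\phi$ to the function $\Psi(u+\phi)e^{-\beta\cD(u,\phi)/4}$, and use $\cD(u-\phi,\phi)=-\cD(u,-\phi)$. By mollification and Fatou's lemma, it follows that (\ref{gibbs}) extends to all compactly supported, piecewise smooth $\phi\in C^{m-1}$. For such $\phi$ we read $\phi^{(m+1)}$ as a measure.

\begin{lemma}\label{lem-exist}
The sequence $u^N$ is tight, and every limit point is the jet of a function whose law is an admissible Gibbs measure.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-exist}]
For $j/L$ in a compact subset of $(0,\infty)$ we have $r(j)\ge cL$. So Lemmas \ref{lem-good} and \ref{lem-apriori}(a) give tightness, and every limit is a jet. Use the Skorokhod representation along a convergent subsequence. Apply Lemma \ref{lem-limit} on $\cG_{N,A}$ with $\rho=L$ and center $0$, so that $s(x)=x$. Letting $A\to\infty$, we get
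\[
\tfrac{\beta N}2\big(H_N(v+\eta)-H_N(v)\big)\to\tfrac\beta4\cD(u,\phi)\quad\text{in probability}.
\]
By (\ref{shift}) and Fatou's lemma, $\le$ holds in (\ref{gibbs}) for bounded continuous $\Psi\ge0$, and hence for all $\Psi\ge0$. Admissibility follows from Lemma \ref{lem-apriori}(b), again letting $A\to\infty$.
\end{proof}

\begin{lemma}\label{lem-bridge}
Every Gibbs measure has the conditional laws described in Theorem \ref{thm-gibbs}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-bridge}]
Let $X$ be the pair of jets at $a$ and $b$. Divide $[a,b]$ into $2^n$ equal parts. Let $\Pi_nu$ be the piecewise polynomial of degree less than $2m$ with the same jets as $u$ at the nodes. Then $z_n=u-\Pi_nu\to0$ in $C^{m-1}[a,b]$, and the $\sigma$-fields $\sigma(X,z_n)$ decrease to some $\sigma$-field $\mathcal F$.

The difference $\Pi_nu-\Pi_0u$ lies in the finite dimensional space $\mathcal S_n$ of such splines with zero jets at $a$ and $b$. This space is orthogonal to $\Pi_0u$ and $z_n$ for the pairing $\int f^{(m)}\phi^{(m)}$. Apply (\ref{gibbs}) to all shifts in $\mathcal S_n$. By uniqueness of Haar measure, for bounded $\Psi$ on $C^{m-1}[a,b]$, the conditional expectation $\EE[\Psi\mid X,z_n]$ is proportional to
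\[
\Gamma_n(\Psi)=\EE_Y\Big[\Psi(f)\,e^{-\frac\beta4\int_a^b(\cW(f)-xf)}\Big],\qquad f=\Pi_0u+\Pi_nY+z_n.
\]
Here $Y$ is the integrated Brownian bridge of Theorem \ref{thm-gibbs} with zero jets at both ends.

Let $\Psi$ be continuous with bounded support. Then $\Gamma_n(\Psi)\to\Gamma(\Psi)$, where $\Gamma$ is defined with $f=\Pi_0u+Y$ and depends only on $X$. For two such functions, backward martingale convergence gives $\EE[\Psi\mid\mathcal F]\,\Gamma(\Psi')=\EE[\Psi'\mid\mathcal F]\,\Gamma(\Psi)$. Condition on $X$ and let $\Psi'\uparrow1$. We find that $\Gamma(1)<\infty$ almost surely and $\EE[\Psi\mid X]=\Gamma(\Psi)/\Gamma(1)$.
\end{proof}

Next we bound the fluctuations at the two ends. For small or large $x$ put
\[
\hbar(x)=\omega(x)^{m+3/2},\qquad f_x(t)=\omega(x)^2u(x+\omega(x)t).
\]
Let $f_*(t)=u_*(1+t)$ for small $x$, and $f_*=1$ for large $x$. By scaling,
\begin{equation}\label{local}
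\cD\big(u,\omega^{-2}\phi((\cdot-x)/\omega)\big)=\hbar^{-2}\cD_s(f_x,\phi),\qquad s(t)=\omega^{2m+2}(x+\omega t).
\end{equation}
At both ends, $s=-2R_{m+1}(f_*)+O(\hbar^2)$ on compact sets of $t$, and the rescaled profile $\bar u$ is $f_*+O(\hbar^2)$ in $C^{m-1}$. Let $\Xi_x(\phi)$ be the derivative of $\cD_s(f_x,\epsilon\phi)$ at $\epsilon=0$. Let $\Omega$ be the event that $d\le\delta$ on the end region $(0,x_0]\cup[1/x_0,\infty)$.

\begin{lemma}\label{lem-fluct}
Consider an admissible Gibbs measure. If $\delta$ is small and then $x_0$ is small, then $\EE[d(x);\Omega]\le C\hbar(x)$ in the end region. Moreover, for each test function $\phi$, we have $\EE[|\Xi_x(\phi)|;\Omega]\le C_\phi\hbar(x)$ as $x\to0$ or $x\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-fluct}]
Let $\phi$ be supported in a compact interval $I$, and suppose that $x+\omega I$ lies in the end region. On $\Omega$ the jet of $f_x$ is bounded on $I$, so
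\begin{equation}\label{second}
\cD_s(f_x,\epsilon\phi)\le\epsilon\Xi_x(\phi)+C_\phi\epsilon^2,\qquad|\epsilon|\le1.
\end{equation}
Take $\epsilon=\pm\hbar$, and use (\ref{local}) and (\ref{gibbs}) with $\Psi=1$. This gives $\EE[e^{\pm\beta\Xi_x(\phi)/(4\hbar)};\Omega]\le C_\phi$, which proves the second claim.

Put $\mathsf m(x)=\EE[d(x);\Omega]$. Expanding $\cW$ around $f_*$, we have on $\Omega$
\[
\Big|\Xi_x(\phi)-\int(f_x-f_*)\cL\phi\Big|\le C_\phi\Big(\hbar^2+\delta\int_Id(x+\omega t)\,dt\Big),
\]
where $\cL$ is the linearization at $f_*$. Therefore
\begin{equation}\label{tested}
\EE\Big[\Big|\int(f_x-f_*)\cL\phi\Big|;\Omega\Big]\le C_\phi\Big(\hbar(x)+\delta\sup_{t\in I}\mathsf m(x+\omega t)\Big).
\end{equation}
For $i<m$ we take $\phi$ to be a cutoff of a solution $\mathcal K_i$ of $\cL\mathcal K_i=\delta_0^{(i)}$, where $\delta_0$ now denotes the point mass. Such a solution is $C^{m-1}$ and piecewise smooth. The integral in (\ref{tested}) is then $\pm(f_x-f_*)^{(i)}(0)$ plus a cutoff error.

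At the right end, Lemma \ref{lem-lin} lets us choose $\mathcal K_i$ exponentially decaying. Cutting off at $M\le|t|\le M+1$ gives
\[
\mathsf m(x)\le C_M\hbar(x)+(Ce^{-cM}+C_M\delta)\sup_{|t|\le M+1}\mathsf m(x+\omega t).
\]
At the left end put $y=1+t$. Lemma \ref{lem-lin} lets us choose $\mathcal K_i$ to be a combination of the powers $y^{2m+2j}$ for $y<1$, and of the powers $y^{-2j-1}$ for $y>1$. Cut off on $[1/(2M),1/M]$ and $[M,2M]$. There $\cL\phi$ is $O(y^2)$ and $O(y^{-2m-3})$, respectively, while $|f_x-f_*|\le y^{-2}d(xy)$. Hence
\[
\mathsf m(x)\le C_M\hbar(x)+\frac CM\sup_{[\frac x{2M},\frac xM]}\mathsf m+\frac C{M^{2m+4}}\sup_{[Mx,2Mx]}\mathsf m+C_M\delta\sup_{[\frac x{2M},2Mx]}\mathsf m.
\]

For $\epsilon>0$, let $\Sigma_\epsilon$ be the supremum of $\mathsf m/(\hbar+\epsilon)$ over the end region. It is finite because $\mathsf m\le\delta$. On the windows above, $\hbar$ changes by a factor at most $2$ at the right end, and $\hbar(xy)=y^{m+3/2}\hbar(x)$ at the left end. Choose $M$ large, and then $\delta$ small. The two inequalities give $\Sigma_\epsilon\le C+\Sigma_\epsilon/2$, with $C$ independent of $\epsilon$. Here $C$ also covers those $x$ whose window leaves the end region, since they lie in a compact set. Now let $\epsilon\to0$.
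\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gibbs}]
For each $k$ there is a $V$ satisfying (\ref{assume}), for instance the one with $h=h_m(x-2)^m$. So by Lemmas \ref{lem-exist} and \ref{lem-bridge}, only uniqueness remains.

Let $X_n\in\mathbb R^{2m}$ consist of the numbers $\hbar^{-1}\omega^{i+2}(u-\bar u)^{(i)}$, $i<m$, at the points $1/n$ and $n$. Under an admissible measure, $\PP(\Omega)\to1$ as $x_0\to0$. So $X_n$ is tight by Lemma \ref{lem-fluct}. Fix a ball $\mathsf B$ centered at $0$ with $\PP(X_n\in\mathsf B)\ge1/2$ for large $n$. We claim that there is $c>0$ such that, for large $n$,
\begin{equation}\label{overlap}
\PP(X_n\in E)\ge c\quad\text{whenever }E\subset\mathsf B\text{ and }|E|\ge|\mathsf B|/2.
\end{equation}

Choose test functions $\psi_i$, $i<m$, supported in $[-\frac12,\frac12]$, whose jets at $0$ form the standard basis. For $z\in\mathbb R^{2m}$, let $\phi_{n,z}$ be the sum of two bumps at $1/n$ and $n$. In the local coordinates (\ref{local}) each bump is $\hbar\sum z_i\psi_i$, formed with the corresponding half of $z$. Adding $\phi_{n,z}$ to $u$ adds $z$ to $X_n$. By (\ref{second}) and Lemma \ref{lem-fluct}, there is $K$ such that
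\[
\PP\big(\cD(u,\phi_{n,z})>K\big)\le2^{-2m-3}\qquad\text{for all }z\in2\mathsf B\text{ and large }n.
\]
The integral of $\PP(X_n+z\in E)$ over $z\in2\mathsf B$ is at least $|\mathsf B|/4$. So this probability is at least $2^{-2m-2}$ for some $z\in2\mathsf B$. By (\ref{gibbs}), $\PP(X_n\in E)\ge e^{-\beta K/4}2^{-2m-3}$, which proves (\ref{overlap}).

Suppose that two admissible measures were mutually singular. Then there would be events depending on $u|_{[1/n,n]}$ whose probabilities tend to $0$ under one measure and to $1$ under the other. By Lemma \ref{lem-bridge} the two measures have the same conditional law given $X_n$, so we could take these events of the form $\{X_n\in E_n\}$. Choose one ball $\mathsf B$ for both measures. Either $E_n$ or its complement fills half of $\mathsf B$, which contradicts (\ref{overlap}).

Finally, let $\PP_1\ne\PP_2$ be admissible. Identity (\ref{gibbs}) says that a measure is unchanged when it is multiplied by a positive function and then translated. This operation commutes with the Jordan decomposition. So the normalized measures $(\PP_1-\PP_2)^\pm$ are Gibbs measures. They are admissible, being absolutely continuous with respect to $\PP_1+\PP_2$, and they are mutually singular. This contradiction finishes the proof.
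\end{proof}

\section{Proofs of the operator part}\label{sec-op}

It remains to pass from the entries to the spectrum. The estimates of Section \ref{sec-coef} say little about the bottom of the matrix. We use the lower bound on the weights to show that eigenvectors near the edge cannot live there.

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-exist} and Theorem \ref{thm-gibbs}, $u^N$ converges in law. By the Skorokhod representation and Lemma \ref{lem-good}, it suffices to prove the convergence of eigenvalues and eigenvectors for a deterministic sequence in $\cG_{N,A}$ along which $u^N$ converges to the jet of some $u$ with $d\to0$ at both ends.

By Hardy's inequality, the form domain of $\mathcal H=-d^2/dx^2+u$ consists of the $\psi\in H_0^1(0,\infty)$ with $\int x^{1/(m+1)}\psi^2<\infty$. So the spectrum is discrete. It is simple, because the Wronskian of two eigenfunctions with the same eigenvalue is constant and integrable.

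\emph{A form bound.} With $a_0=1$ and $\psi_0=0$, the quadratic form of $2-J_N$ on vectors supported in $[1,L^2]$ is
\[
\mathfrak q(\psi)=\sum_{n\ge0}a_n(\Delta\psi_n)^2+\sum_{n\ge1}p_n\psi_n^2,\qquad p_n=2-b_n-a_n-a_{n-1}.
\]
By (\ref{coords}) and Lemma \ref{lem-apriori}(a), $p_n=u_n+O(r(n)^{-3})$.

Define $\mathfrak q_V$ and $p_n^V$ in the same way for $J_V$. By (\ref{JV}), $p_n^V\ge0$ for large $n$. Since $\int(2-x)^{-1}d\mu_V<\infty$, the Cauchy--Schwarz inequality in the spectral representation gives $\psi_n^2\le C_n\mathfrak q_V(\psi)$ for each $n$. Together these imply $\mathfrak q_V(\psi)\ge c\sum(\Delta\psi_n)^2$.

By (G2) and Lemma \ref{lem-apriori}, $\sup_{n\le L^2}|a_n-a_n^V|\to0$. Also, for any $\delta>0$ there is $K$ such that, for large $N$,
\[
|p_n-p_n^V|\le\delta n^{-2}\quad(n\le L/K),\qquad
L^2(p_n-p_n^V)\ge c(n/L)^{\frac1{m+1}}-C\quad(L/K\le n\le L^2).
\]
Take $\delta$ small and use Hardy's inequality $\sum\psi_n^2/n^2\le4\sum(\Delta\psi_n)^2$. For $\psi$ supported in $[1,L^2]$ we obtain
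\begin{equation}\label{form}
L^2\mathfrak q(\psi)\ge c\sum_n\Big(L^2(\Delta\psi_n)^2+(n/L)^{\frac1{m+1}}\psi_n^2\Big)-C\sum_n\psi_n^2.
\end{equation}

\emph{Localization.} Let $\psi$ be a unit eigenvector of $J_N$ whose eigenvalue $E$ satisfies $L^2(2-E)\le C$. On $[L^2/2,L^2]$ we have $p_n\ge cL^{-2+1/(m+1)}$. So $e^{\pm n/L}$ are supersolutions of $(E-J_N)\psi=0$ there, and the maximum principle gives $|\psi_n|\le Ce^{-L/4}$ near $n_0=\lfloor3L^2/4\rfloor$.

Put $\tilde\psi=\psi1_{[1,n_0]}$. Then $\|(J_N-E)\tilde\psi\|\le Ce^{-L/4}$. By the separation in (G1), $\|\tilde\psi-\alpha\psi\|\le CN^6e^{-L/4}$ for some scalar $\alpha$. But $\tilde\psi_1=\psi_1$, and $\psi_1^2$ is one of the weights. So (G1) gives $|1-\alpha|\le N^Ce^{-L/4}$. Thus $\|\psi-\tilde\psi\|\to0$ and $L^2\mathfrak q(\tilde\psi)=L^2(2-E)\|\tilde\psi\|^2+o(1)$.

By (\ref{form}), $L^2(2-E)$ is bounded below, and such eigenvectors are precompact in $L_2(0,\infty)$. Their limits lie in the form domain of $\mathcal H$.

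\emph{Convergence.} For $\phi\in C_c^\infty(0,\infty)$, the matrix $L^2(2-J_N)$ applied to the discretization of $\phi$ converges in $L_2$ to $\mathcal H\phi$. These functions form a form core. So by the min-max principle, the upper limit of the $p$th eigenvalue is at most the $p$th eigenvalue of $\mathcal H$.

Hence the localization applies to the first $p$ eigenvectors. Along a subsequence they converge to orthonormal functions in the form domain, and their eigenvalues converge too. Testing against $\phi$ shows that the limits are eigenfunctions of $\mathcal H$. This gives the matching lower bound for the $p$th eigenvalue. Since the spectrum of $\mathcal H$ is simple, the eigenvectors converge up to sign.
\end{proof}

\end{document}
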